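\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{thmIII}{Theorem III}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\title[Representations of small cancellation groups]{The topology of representations of small cancellation groups in semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex semisimple group and let $\Gamma$ have a $C(R)$ small cancellation presentation with $m$ relators in which every generator occurs at most $d$ times. We prove that $\Hom(\Gamma,G)\to\Map_*(B\Gamma,BG)$ is highly connected when $R$ is large in terms of $G$, $d$ and $m$. Surface groups are the case $d=2$, where such results come from the gauge theory of Atiyah and Bott. For general $d$ the statement fails for a maximal compact subgroup $K\subset G$. However, if $G$ is simply connected and the relator is a product of many short words in disjoint variables, then $\Hom(\Gamma,K)\hookrightarrow\Hom(\Gamma,G)$ is a homology isomorphism in a linear range.
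\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma=\langle x_1,\dots,x_r\mid w_1,\dots,w_m\rangle$ be a finitely presented group, let $G$ be a connected complex semisimple group and let $K\subset G$ be a maximal compact subgroup. The representation variety $\Hom(\Gamma,G)$, with its Hausdorff topology, is the fibre over the identity of the \emph{relator map}
\[
W=(w_1,\dots,w_m)\colon G^r\to G^m .
\]
Its homotopy type has been approached in two ways. When $\Gamma$ is nilpotent, Bergeron \cite{Be}, extending Pettet and Souto \cite{PS}, showed that it deformation retracts onto $\Hom(\Gamma,K)$. When $\Gamma$ is the fundamental group of a surface of large genus, gauge theory compares it with a mapping space through the \emph{classifying map}
\[
\Hom(\Gamma,G)\to\Map_*(B\Gamma,BG),\qquad \rho\mapsto B\rho .
\]
Every generator occurs twice in a surface relator. In this paper we show that the second comparison survives when ``twice'' is replaced by any bounded number of times.

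The \emph{valence} of a presentation is the largest total number of occurrences of a generator and its inverse in the relators. Assume that the relators are cyclically reduced. A \emph{piece} is a nontrivial word which can be read on the cyclic words $w_j$ in two ways, differing in starting point or in direction. The presentation satisfies $C(R)$ if no cyclic permutation of a relator is a concatenation of fewer than $R$ pieces. A map is \emph{$k$--connected} if it is bijective on $\pi_j$ for $j<k$ and onto on $\pi_k$, for all base points.

\begin{thmI}
Let $G$ be a connected complex semisimple group and let $d,m\geq1$. There are constants $\varepsilon>0$ and $C$, depending only on $G$, $d$ and $m$, with the following property. If $\Gamma$ has a $C(R)$ presentation with $r$ generators, $m$ relators and valence at most $d$, then
\[
\Hom(\Gamma,G)\to\Map_*(B\Gamma,BG)
\]
is $k$--connected for every integer $k$ with $0\leq k\leq R^\varepsilon-C$. If $R^\varepsilon\geq C+1$, then $\Hom(\Gamma,G)$ is a normal local complete intersection of dimension $(r-m)\dim G$, whose irreducible components are disjoint and indexed by $H^2(\Gamma;\pi_1G)$.
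\end{thmI}

Neither hypothesis on the presentation can be dropped. The square of a surface relator has valence $4$, but it gives a disconnected space $\Hom(\Gamma,\SL_2\C)$, while the mapping space is connected. The relator $[x_1,z]\cdots[x_r,z]$ satisfies $C(4r)$ for $r\geq2$, but the locus $z=1$ is a proper subvariety of $\Hom(\Gamma,G)$ which already has the expected dimension.

Nor can Theorem I be obtained by retracting onto $\Hom(\Gamma,K)$. In Appendix \ref{app} we construct one-relator groups of bounded valence, with $R$ arbitrarily large, for which $\Hom(\Gamma,\SU_2)$ is disconnected. There is, however, a family of relators for which the complex statement needs no bound on the valence, and for which a form of Bergeron's comparison holds.

\begin{thmII}
Let $u_1,\dots,u_t$ be nontrivial reduced words in pairwise disjoint sets of generators, and let $\Gamma$ be the group with the single relator $u_1\cdots u_t$. Let $G$ be a connected complex semisimple group of dimension $n$.
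\begin{enumerate}
\item If $t\geq8n+8$, the classifying map of $\Hom(\Gamma,G)$ is $(\lfloor t/2\rfloor-2n-1)$--connected.
\item If $G$ is simply connected and every $u_i$ has length at most $\ell$, then $\Hom(\Gamma,K)\hookrightarrow\Hom(\Gamma,G)$ is an isomorphism on integral homology in degrees at most $ct-C$. Here $c>0$ and $C$ depend only on $G$ and $\ell$.
\end{enumerate}
\end{thmII}

The constants in (2) must depend on $\ell$. Thom \cite{Th} found nontrivial words whose values on $K$ are all arbitrarily close to $1$. For suitable words of this kind, the relator map of $K$ has its image in a small ball. The classifying map of $\Hom(\Gamma,K)$ then factors through $K^r$ up to homotopy, and so misses $H_2$.

Both theorems come from a statement about convolutions. The \emph{convolution} of maps $f_i\colon X_i\to H$ into a group is the map
\[
f_1*\cdots*f_t\colon X_1\times\cdots\times X_t\to H,\qquad (x_1,\dots,x_t)\mapsto f_1(x_1)\cdots f_t(x_t).
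\]
Our main technical result says that a long convolution behaves like a fibration.

\begin{thmIII}
Let $H$ be a simply connected complex semisimple group of dimension $n$. Let $f_1,\dots,f_t$ be dominant morphisms to $H$ from simply connected smooth irreducible varieties. If $t\geq 8n+8$, then the inclusion of any fibre of $f_1*\cdots*f_t$ into the homotopy fibre is $(\lfloor t/2\rfloor-2n-1)$--connected.
\end{thmIII}

A small cancellation relator is not a convolution, because its generators are interleaved. We show that it becomes one, with values in a larger group $G^e$, after most of the generators are frozen. Theorem I then follows from a version of Theorem III in families.

\subsection{Historical remarks and applications}
The comparison with a mapping space goes back to Atiyah and Bott \cite{AB}, who treated compact groups and orientable surfaces. See Daskalopoulos--Uhlenbeck \cite{DU} and Ramras \cite{Ra} for homotopy groups, and Ho--Liu \cite{HL} for nonorientable surfaces. For complex groups, components and homotopy groups were computed by Li \cite{Li}, Bradlow--Garc\'{\i}a-Prada--Gothen \cite{BGG} and Biswas--Lawton--Ramras \cite{BLR}. These results are all specific to surfaces. The groups for which a retraction onto compact representations exists are studied by Florentino and Lawton \cite{FL}.

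On the algebraic side, Larsen, Shalev and Tiep \cite{LST} proved that a convolution of two word maps on a simply connected group has irreducible generic fibre. Glazer and Hendel \cite{GH} proved that long convolutions of dominant morphisms are flat with normal fibres. Becker, Breuillard and Varj\'u obtained irreducibility results for character varieties of random groups under the generalized Riemann hypothesis; see the survey \cite{BG}. As far as we know, the higher homotopy groups of the fibres had not been determined in these settings. Theorem I is close in spirit to the regularity of polynomials of bounded degree and high rank \cite{AH,KZ}, with valence in place of degree and $R$ in place of rank.

The mapping space is easy to compute with. Suppose that $G$ is simple and simply connected, with fundamental degrees $d_i$, and that $R$ is large. Then $\Hom(\Gamma,G)$ is irreducible and simply connected, and its second homotopy group is $H^2(\Gamma;\Z)$. In the range of Theorem I, its Poincar\'e series agrees with
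\[
\prod_i\frac{(1+q^{2d_i-1})^{b_1(\Gamma)}}{(1-q^{2d_i-2})^{b_2(\Gamma)}} .
\]
This applies to generic relators of given valence. Indeed, a random arrangement of $d$ copies of each of $r$ generators has no piece of length three, with probability tending to one as $r\to\infty$.

We do not claim that our ranges are sharp. We also do not know whether the constants in Theorem I can be made independent of $m$, or whether Theorem II(2) holds for homotopy groups.

\subsection{Outline of the paper}
Section \ref{alg} contains the facts about word maps that we need. Section \ref{conv} studies convolutions and proves Theorem III in families. In Section \ref{rep} we find a convolution inside a small cancellation presentation and prove Theorems I and II(1). Section \ref{cpt} proves Theorem II(2).

\section{Algebraic groups}\label{alg}

Varieties are complex and quasi-projective. In this section, ``dense'', ``open'' and ``closed'' refer to the Zariski topology.

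\subsection{Word maps}
We use two known results about a connected complex semisimple group $G$. Borel \cite{Bo} proved that every nontrivial word defines a dominant map $G^r\to G$. Breuillard, Green, Guralnick and Tao \cite[Theorem 1.1]{BGGT} proved that $G$ contains a nonabelian free subgroup which is \emph{strongly dense}: any two noncommuting elements of it generate a dense subgroup. Passing to subgroups gives strongly dense free groups of every finite rank at least two.

Recall also that a morphism of smooth irreducible varieties is dominant if and only if it is a submersion at some point. Dominance is therefore an open condition in families.

\subsection{Two dimension counts}
Call an irreducible constructible subset $Y$ of a connected algebraic group $H$ \emph{generating} if $YY^{-1}$ generates a dense subgroup. The following lemma is standard.

\begin{lemma}\label{growth}
A product of at least $\dim H$ generating subsets is dense in $H$.
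\end{lemma}
\begin{proof}
Let $Z$ be closed and irreducible, and let $Y$ be generating. If $\dim\overline{ZY}=\dim Z$, then $Zy=\overline{ZY}$ for all $y\in Y$. So $Z$ is invariant under $YY^{-1}$, and $Z=H$. Thus each factor raises the dimension until the product is dense.
\end{proof}

The next lemma is an algebraic form of Shearer's entropy inequality.

\begin{lemma}\label{shearer}
Let $Z_1,\dots,Z_s$ be proper closed subsets of $G^r$, where $Z_i$ is defined by conditions on the coordinates in $J_i\subset\{1,\dots,r\}$. If each coordinate lies in at most $d$ of the sets $J_i$, then $\bigcap Z_i$ has codimension at least $s/d$.
\end{lemma}
\begin{proof}
Let $Z$ be an irreducible component of the intersection. In its function field, let $\dim G-\delta_\nu$ be the transcendence degree of the $\nu$th coordinate over the earlier ones. Then $\sum\delta_\nu$ is the codimension of $Z$. If $\delta_\nu=0$ for all $\nu\in J_i$, then $Z$ dominates $G^{J_i}$, which is impossible. So every $J_i$ contains some $\nu$ with $\delta_\nu\geq1$, and there are at least $s/d$ such $\nu$.
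\end{proof}

\subsection{Distinct words are independent}
We now show that distinct words remain unrelated when some of their letters are frozen at general values.

\begin{proposition}\label{indep}
Let $G$ be simple and let $S,T$ be disjoint finite sets of letters. Let $U_1,\dots,U_e$ be reduced words in $S\cup T$, each beginning and ending with a letter of $S^{\pm1}$. Suppose that $U_a\neq U_{a'}^{\pm1}$ for $a\neq a'$. For $b\in G^T$, let $Y_b\subset G^e$ be the image of $G^S$ under $(U_1,\dots,U_e)$. Then $Y_b$ is generating for all $b$ in a nonempty open subset of $G^T$.
\end{proposition}
\begin{proof}
Let $M_b$ be the closure of the group generated by $Y_bY_b^{-1}$. It is connected. By Goursat's lemma for simple Lie algebras, it suffices to show that $M_b$ surjects onto each factor and each pair of factors of $G^e$.

Take disjoint copies $S_0,S_1,S_2$ of $S$, and write $U_a(S_i)$ for the corresponding copy of $U_a$. The words
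\[
\lambda_a=U_a(S_0)U_a(S_1)^{-1}\quad\text{and}\quad U_a(S_0)U_a(S_2)^{-1}
\]
are cyclically reduced and involve different sets of letters, so they do not commute. Send the letters of $T\cup S_0\cup S_1\cup S_2$ to a basis of a strongly dense free group. This gives a point $b$ for which $M_b$ surjects onto the $a$th factor. By Lemma \ref{growth}, this surjectivity is equivalent to the density of the projection of $(Y_bY_b^{-1})^{\dim G}$. So it holds for $b$ in a nonempty open set.

Suppose that $M_b$ surjects onto the factors $a$ and $a'$ but not onto their product. Then the Lie algebra of its image is the graph of an automorphism of $\mathfrak g$. Hence $\tr\Ad\lambda_a=\tr\Ad\lambda_{a'}$ at $b$, for all values of $S_0$ and $S_1$. It remains to show that this identity cannot hold for all $b$. Suppose that it does.

We claim that $\varphi(\lambda_a)$ and $\varphi(\lambda_{a'})$ have the same cyclically reduced length, for every homomorphism $\varphi$ to a finitely generated free group. Send the basis of that free group to conjugates of $\mathrm{diag}(z,z^{-1})$ in $\SL_2\C$, with fixed eigenlines which are all distinct. The trace of a cyclically reduced word of length $l$ is then a Laurent polynomial in $z$ of degree exactly $l$. For a nontrivial homomorphism $\SL_2\C\to G$, the restriction of $\tr\Ad$ is a nonconstant polynomial in the trace. The claim follows by comparing degrees.

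Now let $g$ be any word in $T\cup S_0$. Let $V_a$ be obtained from $U_a(S_1)$ by conjugating each letter of $T$ by $g$. Its reduced form begins and ends with letters of $S_1^{\pm1}$. Consider two substitutions, both of which conjugate $T$ by $g$ and fix $S_1$. The first sends $S_0$ to $S_2$, and the second conjugates $S_0$ by $g$. The images of $\lambda_a$ have cyclically reduced lengths
\[
2|V_a|\qquad\text{and}\qquad|gU_a(S_0)g^{-1}|+|V_a| .
\]
By the claim, $|gU_a(S_0)g^{-1}|=|gU_{a'}(S_0)g^{-1}|$ for all $g$. So $U_a(S_0)$ and $U_{a'}(S_0)$ have the same displacement function on the Cayley tree. They therefore have the same axis and the same translation length. This gives $U_a=U_{a'}^{\pm1}$, a contradiction.
\end{proof}

\section{Convolutions}\label{conv}

This section applies to compact groups as well as complex ones. Until Section \ref{fam}, dimensions are real, manifolds are oriented, and manifolds and maps are semialgebraic. We use bounded constructible complexes of sheaves of abelian groups \cite{KS,Sc}, and we write $\cH^i$ for their cohomology sheaves.

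\subsection{Levels}
For a map of manifolds $f\colon X\to Y$, put
\[
f_\sharp=Rf_![\dim X-\dim Y].
\]
By Poincar\'e duality, $H_c^{\dim Y-j}(U;f_\sharp\Z)=H_j(f^{-1}U)$ for open $U\subset Y$. If $f$ is a submersion, the stalk of $\cH^{-j}(f_\sharp\Z)$ at $y$ is $H_j(f^{-1}y)$. Since $f^!\Z=\Z[\dim X-\dim Y]$, there is always a trace map $f_\sharp\Z\to\Z$.

Say that a complex $\cA$ on $Y$ has \emph{level $a$} if, for every $i$, the support of $\cH^i(\cA)$ has codimension at least $a+i$. The sheaf $\Z$ has level $0$. We need three properties.
\begin{enumerate}
\item[(L1)] If $\cA$ has level $a$, then $\cH^i(\cA)=0$ for $i>\dim Y-a$.
\item[(L2)] Levels add under external tensor products.
\item[(L3)] If $\cA$ has level $a$, then so does $f_\sharp\cA$.
\end{enumerate}
The first two are immediate. For the third, the stalk of $\cH^i(f_\sharp\cA)$ at $y$ is built from the groups $H^p_c(f^{-1}y;\cH^q\cA)$ with $p+q=i+\dim X-\dim Y$. Such a group vanishes unless $f^{-1}y$ meets the support of $\cH^q\cA$ in dimension at least $p$. The set of such $y$ has dimension at most $(\dim X-a-q)-p=\dim Y-a-i$.

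\subsection{Long convolutions are locally constant}
Let $H$ be a simply connected compact or complex semisimple group. Call a smooth map $f\colon X\to H$ \emph{good} if:
\begin{enumerate}
\item its critical locus is nowhere dense;
\item outside a subset of $H$ of codimension one, its fibres are nonempty and connected;
\item outside a subset of $H$ of codimension two, every fibre contains a regular point.
\end{enumerate}

\begin{proposition}\label{constant}
Let $f=f_1*\cdots*f_t$, where at least $s$ of the $f_i$ are good. Let $\pi\colon H\to Y$ be the projection of a product decomposition of the manifold $H$. Then $\cH^i((\pi f)_\sharp\Z)$ is locally constant for all $i>\dim Y-s$.
\end{proposition}
\begin{proof}
Put $\cA_\nu=(f_\nu)_\sharp\Z$. If $f_\nu$ is good, define $\cN_\nu$ by the triangle $\cN_\nu\to\cA_\nu\to\Z$ containing the trace map. We check that $\cN_\nu$ has level $1$.

Let $i\geq1$. If $\cH^i(\cA_\nu)$ has a nonzero stalk at $y$, then the dimension of the fibre over $y$ exceeds the expected one by at least $i$. The part of the fibre which has excess dimension consists of critical points. By (1), such $y$ form a set of codimension at least $i+1$. By (2) and Sard's theorem, $\cH^0(\cA_\nu)\to\Z$ is an isomorphism outside codimension one. It is onto at every $y$ whose fibre contains a regular point, and so outside codimension two by (3). The long exact sequence now shows that $\cN_\nu$ has level $1$.

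If $f_\nu$ is not good, put $\cN_\nu=\cA_\nu$, which has level $0$.

For complexes on $H$, let $\cA*\cA'$ be the image of $\cA\boxtimes\cA'$ under $\mu_\sharp$, where $\mu$ is the multiplication map. Then $f_\sharp\Z=\cA_1*\cdots*\cA_t$. The change of variables $(g,h)\mapsto(gh,h)$ shows that $\Z*\cA$ is a constant complex for every $\cA$. The same holds for $\cA*\Z$, and for any convolution with a factor $\Z$. Replacing one factor at a time, we obtain a triangle
\[
\cN_1*\cdots*\cN_t\to f_\sharp\Z\to\cL,
\]
where $\cL$ has locally constant cohomology sheaves. By (L2) and (L3), the first term has level $s$. Now apply $\pi_\sharp$. It preserves levels and local constancy, so (L1) finishes the proof.
\end{proof}

In the complex case good maps are easy to find. The following is a form of the irreducibility result of Larsen--Shalev--Tiep \cite{LST}; see also \cite{BG}. We include a proof.

\begin{lemma}\label{pair}
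Let $H$ be complex. If $f_1$ and $f_2$ are dominant morphisms to $H$ from smooth irreducible varieties, then $f_1*f_2$ is good.
\end{lemma}
\begin{proof}
We need only show that the general fibre is connected. Choose nonempty Zariski open sets $U_i\subset H$ over which $f_i$ is a smooth fibre bundle, with fibre $F_i$. The group $\pi_1(U_i)$ acts transitively on $\pi_0(F_i)$. For general $g$, a dense open part of the fibre of $f_1*f_2$ over $g$ is a bundle with fibre $F_1\times F_2$ over $V=U_1\cap U_2'$, where $U_2'=gU_2^{-1}$. So it suffices to show that $\pi_1(V)\to\pi_1(U_1)\times\pi_1(U_2')$ is onto.

Both components of this map are onto. For general $g$, every divisor in $H\smallsetminus U_1$ meets $U_2'$, so a meridian of it lies in the kernel of $\pi_1(V)\to\pi_1(U_2')$. These meridians normally generate $\pi_1(U_1)$, because $H$ is simply connected. Hence that kernel surjects onto $\pi_1(U_1)$.
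\end{proof}

\subsection{Fibres and homotopy fibres}
Call a map \emph{homologically $k$--connected} if it is bijective on $H_j$ for $j<k$ and onto on $H_k$. The next lemma is a version, in a range, of the homology fibration criterion of McDuff and Segal \cite{MS}.

\begin{lemma}\label{hofib}
Let $f\colon X\to Y$ be a submersion or a proper map, with $Y$ simply connected. Suppose that $\cH^{-j}(f_\sharp\Z)$ is locally constant for all $j\leq k$. Then the inclusion of any fibre of $f$ into the homotopy fibre is homologically $k$--connected.
\end{lemma}
\begin{proof}
Let $U\subset Y$ be an open set diffeomorphic to a ball. The compactly supported cohomology of $U$ with constant coefficients is concentrated in the top degree. The hypercohomology spectral sequence therefore gives
\[
H_j(f^{-1}U)\cong\cH^{-j}(f_\sharp\Z)_y\qquad(y\in U,\ j\leq k).
\]
In particular, these groups do not change under inclusions of balls. If $f$ is a submersion, the isomorphism is induced by the inclusion of $f^{-1}y$ in $f^{-1}U$. If $f$ is proper, this inclusion is a homotopy equivalence for small round balls centred at $y$, by semialgebraic triviality. So we may replace the fibre by $f^{-1}U$.

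Let $p\colon P\to Y$ be the fibration associated with $f$. By the five lemma, the groups $C_q=H_q(p^{-1}U,f^{-1}U)$ form a local system on $Y$ for $q\leq k$. This system is constant. The Mayer--Vietoris spectral sequence of a good cover of $Y$ converges to $H_*(P,X)=0$. If $q\leq k$ were minimal with $C_q\neq0$, then $E^2_{0,q}=C_q$ would survive. Hence $C_q=0$ for all $q\leq k$.
\end{proof}

\subsection{Convolutions in families}\label{fam}
From now on, dimensions of varieties are complex. Let $H$ be a simply connected complex semisimple group of dimension $n$. Let $B,X_1,\dots,X_t,Y,Y'$ be simply connected smooth irreducible varieties. Suppose that we are given morphisms $f_i\colon B\times X_i\to H$ and an isomorphism $B\times H\cong B\times Y\times Y'$ over $B$. Let $\pi\colon B\times H\to Y$ be the resulting projection. On $X=B\times\prod X_i$, define
\[
W(b,x)=\pi\bigl(b,\,f_1(b,x_1)\cdots f_t(b,x_t)\bigr).
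\]
Divide the indices $1,\dots,t$ into an initial and a final segment, which we call the two \emph{halves}.

\begin{theorem}\label{families}
Let $s\geq4n+4$, and let $B'\subset B$ be a Zariski open set whose complement has codimension at least $s$. Suppose that for every $b\in B'$, each half contains at least $s$ indices $i$ for which $f_i(b,\cdot)$ is dominant. Then every fibre $F$ of $W$ is a normal irreducible local complete intersection of dimension $\dim X-\dim Y$. The inclusion of $F$ into the homotopy fibre is $(s-2n-1)$--connected.
\end{theorem}

Theorem III is the case where $B$ and $Y'$ are points and $s=\lfloor t/2\rfloor$. We use two known results in the proof.

\begin{itemize}
\item (Nori \cite[Lemma 1.5]{No}.) Let $E\to T$ be a smooth surjective morphism of smooth connected varieties with connected fibres. If $E_0$ is a general fibre, then $\pi_1(E_0)\to\pi_1(E)\to\pi_1(T)\to1$ is exact.
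\item (Hamm \cite{Ha}.) The link of a point on a local complete intersection of dimension $c$ is $(c-2)$--connected.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{families}]
Put $k=s-2n-1$. Let $X^\circ\subset X$ be the set of $(b,x)$ such that $b\in B'$ and each half contains an index $i$ for which $f_i(b,\cdot)$ is a submersion at $x_i$. The complement of $X^\circ$ has codimension at least $s$, both in $X$ and in each slice over a point of $B'$. In particular, $X^\circ$ is simply connected. The map
\[
\Psi\colon X^\circ\to B'\times Y,\qquad(b,x)\mapsto(b,W(b,x))
\]
is a submersion. Let $F=W^{-1}(y)$ and $F^\circ=F\cap X^\circ$.

\emph{Step 1: homology.} Fix $b\in B'$. A convolution with a dominant factor is dominant. By Lemma \ref{pair}, we can therefore group the maps $f_i(b,\cdot)$ into $s$ consecutive bunches whose convolutions are good. We apply Proposition \ref{constant} to these bunches.

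Next we remove the complement of $X^\circ$ from the slice. The constant sheaf on this complement has level $2s$. By (L1) and (L3), removing it does not change the sheaves $\cH^{-j}$ with $j\leq k$. Hence $\cH^{-j}(\Psi_\sharp\Z)$ is locally constant on each slice $\{b\}\times Y$, for all $j\leq k$.

If $U\subset Y$ is a ball, the restrictions of these sheaves to $B'\times U$ are therefore pulled back from $B'$ \cite[Proposition 2.7.8]{KS}. Let $\mathrm{pr}\colon B'\times Y\to Y$ be the projection. The functor $\mathrm{pr}_\sharp$ sends such sheaves to complexes with locally constant cohomology. It also sends complexes concentrated in degrees less than $-k$ to complexes of the same kind. Thus $\cH^{-j}((W|_{X^\circ})_\sharp\Z)$ is locally constant for $j\leq k$.

Let $P$ be the homotopy fibre of $W|_{X^\circ}$. By Lemma \ref{hofib}, the map $F^\circ\to P$ is homologically $k$--connected. The space $P$ is simply connected, because $X^\circ$ is simply connected and $\pi_2(Y)\subset\pi_2(H)=0$. Hence $F^\circ$ is connected and $H_1(F^\circ)=0$.

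\emph{Step 2: the fundamental group.} Write $x=(x',x'')$ according to the halves. Let $\Phi'(b,x')$ and $\Phi''(b,x'')$ be the two partial convolutions, each restricted to the open set where $b\in B'$ and one of its factors is a submersion. Apply the argument of Step 1 to $\Phi'(b,\cdot)$, with target $H$. There are $\lfloor s/2\rfloor\geq2n+2$ good bunches. So every fibre of $\Phi'(b,\cdot)$ is nonempty and connected, and the same holds for $\Phi''(b,\cdot)$.

Consider the variety
\[
T=\{(b,h,x''):\pi(b,h\,\Phi''(b,x''))=y\}.
\]
It is the product of $Y'$ with the domain of $\Phi''$, so it is smooth and simply connected. The map $F^\circ\to T$ which replaces $x'$ by $h=\Phi'(b,x')$ is smooth and surjective, with connected fibres.

Choose a general point $(b,x',x'')$ of $F^\circ$. Let $E'$ and $E''$ be the fibres of $\Phi'(b,\cdot)$ and $\Phi''(b,\cdot)$ through $x'$ and $x''$. By Nori's lemma, $\pi_1(E')$ surjects onto $\pi_1(F^\circ)$. By symmetry, so does $\pi_1(E'')$. Their images commute, because $\{b\}\times E'\times E''\subset F^\circ$. Hence $\pi_1(F^\circ)$ is abelian, and it is trivial by Step 1. Whitehead's theorem now shows that $F^\circ\to P$ is $k$--connected.

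\emph{Step 3: the singular points.} Every component of $F$ has dimension at least $\dim X-\dim Y$, while $F\smallsetminus F^\circ$ has dimension at most $\dim X-s$. So $F$ is a local complete intersection of the stated dimension, and $F\smallsetminus F^\circ$ has codimension at least $s-n\geq2$ in it. Since $F^\circ$ is smooth and connected, $F$ is normal and irreducible.

Choose a Whitney stratification of $F$ in which $F\smallsetminus F^\circ$ is a union of strata. A normal slice to one of these strata is a local complete intersection of dimension at least $s-n$. By Hamm's theorem, its link is $(s-n-2)$--connected. Each stratum has a neighbourhood which is a bundle of cones over its link. Adding the strata one at a time, we see that $F^\circ\to F$ is $(s-n-1)$--connected.

Finally, $X^\circ\to X$ is $(2s-1)$--connected. So is the map from $P$ to the homotopy fibre of $W$. Combining this with Step 2 and the previous paragraph proves the theorem.
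\end{proof}

\section{The representation variety}\label{rep}

\subsection{Reductions}\label{red}
The presentation complex is a model for $B\Gamma$ if the presentation satisfies $C(6)$, or if it has one relator which is not a proper power \cite{LS}. This complex is the mapping cone of a map between wedges of $m$ and $r$ circles. So $\Map_*(B\Gamma,BG)$ is the homotopy fibre of $W\colon G^r\to G^m$ over the identity, and the classifying map is the inclusion of the fibre.

Let $\widetilde G\to G$ be the universal cover, with kernel $A$. Pull back the covering $\widetilde G^r\to G^r$ to the fibre and to the homotopy fibre of $W$. We obtain the disjoint unions, over the points of $A^m$, of the fibres and of the homotopy fibres of the relator map of $\widetilde G$.

It therefore suffices to treat \emph{all} fibres of $W$ when $G$ is simply connected. Such a group is a product of simple ones, and $W$ splits accordingly. So we may also assume that $G$ is simple when this is convenient.

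\begin{proof}[Proof of Theorem II(1)]
The relator map is the convolution of the word maps of the $u_i$. These are dominant by Borel's theorem, so Theorem III applies.
\end{proof}

Now consider a presentation as in Theorem I. Suppose that some generator occurs exactly once, say in $w_1$. An automorphism of the free group replaces this generator by $w_1$ and fixes the others. It turns $W$ into the product of $\mathrm{id}_G$ with the relator map of $w_2,\dots,w_m$, and these relators still satisfy $C(R)$. By induction, we may assume that every letter of every relator is a piece.

\subsection{Lanes}
We now find the convolution. The Ramsey-type argument below resembles the one used by Alon and Maass \cite{AM} for branching programs which read each variable a bounded number of times.

\begin{lemma}\label{lanes}
There are $c,\varepsilon>0$, depending only on $d$ and $m$, such that the following holds for large $R$. There are $N\geq cR^\varepsilon$ disjoint sets of generators $S_1,\dots,S_N$ and at most $dm$ disjoint subwords $L_a$ of the relators, called \emph{lanes}. After some lanes are replaced by their inverses, they have these properties.
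\begin{enumerate}
\item Every occurrence of a generator in $S=\bigcup S_i$ lies in a lane, and
\[
L_a=U_{a,1}\,c_{a,1}\,U_{a,2}\,c_{a,2}\cdots U_{a,N}\,c_{a,N}.
\]
Here $U_{a,i}$ begins and ends with a letter of $S_i^{\pm1}$ and contains no letter from another $S_j$. The words $c_{a,i}$ contain no letter from $S$.
\item For two lanes, either $L_a=L_{a'}$ as words, or $U_{a,i}\neq U_{a',i}^{\pm1}$ for all $i$.
\item Every relator contains a lane which is not equal to any other lane.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the relators one after another and number the positions. In each relator, mark the first position. Having made a mark, put the next mark at the first position for which the subword from the old mark to the new one, inclusive, is not a piece. Cutting just before each mark writes the relator as a concatenation of pieces. So each relator has at least $R$ marks. No subword containing two marks is a piece.

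Each generator accounts for at most $d$ marks. We can therefore choose $\lfloor R/dm\rfloor$ marks in each relator so that the generators at all the chosen marks are distinct. Let $T_i$ be the set of $m$ generators found at the $i$th chosen marks of the $m$ relators. Let
\[
p_1(i)<\dots<p_\delta(i),\qquad\delta\leq dm,
\]
be all the positions at which generators of $T_i$ occur. We call $\nu$ the \emph{rank} of the position $p_\nu(i)$.

We now thin out the set of indices $i$ a bounded number of times. Each operation divides its size by a bounded number or takes at worst its square root.

(a) By the pigeonhole principle, we make the following data independent of $i$: the number $\delta$, the relator containing each $p_\nu(i)$, and the ranks of the $m$ chosen marks.

(b) By the Erd\H{o}s--Szekeres theorem, we make each $p_\nu$ a monotone function of $i$.

(c) Among any $M$ intervals, either $\sqrt M$ are pairwise disjoint or $\sqrt M$ have a common point. For each $\nu<\delta$, we thus arrange that the intervals $[p_\nu(i),p_{\nu+1}(i)]$ are pairwise disjoint or have a common point.

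In the first case we \emph{link} $\nu$ to $\nu+1$. Linked ranks lie in the same relator and are monotone in the same direction. In the second case, all positions of rank at most $\nu$ precede all positions of larger rank. Each maximal run of linked ranks defines a lane, namely the shortest subword containing all positions with those ranks. The lanes are disjoint, and they shrink as further indices are discarded. We invert the lanes in which the $p_\nu$ decrease.

(d) If $\nu$ is linked to $\nu+1$ and both functions increase, then $p_{\nu+1}(i)<p_\nu(i')$, where $i'$ is the index after $i$. The decreasing case is symmetric. We keep only every $\delta$th index. Then, within each lane, all letters from $T_i$ precede all letters from $T_j$ whenever $i<j$.

(e) For $i\leq j$, let $U_a(i,j)$ be the part of the lane $L_a$ from its first letter in $T_i^{\pm1}$ to its last letter in $T_j^{\pm1}$. Fix two lanes. Declare $i<j$ equivalent if $U_a(i,j)=U_{a'}(i,j)$. Such an equality implies the corresponding equality for every pair of indices between $i$ and $j$. Equalities for $(i,j)$ and $(j,l)$ glue to an equality for $(i,l)$. So we have an equivalence relation whose classes are intervals.

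We pass either to one large class or to a set of representatives of the classes, and we do this for each pair of lanes. Any two lanes are then equal, or satisfy $U_a(i,j)\neq U_{a'}(i,j)$ for all $i<j$.

Relabel the remaining indices as $1,\dots,2N$, discarding one if necessary. Put $S_i=T_{2i-1}\cup T_{2i}$ and $U_{a,i}=U_a(2i-1,2i)$. Property (1) follows from (d). Property (2) follows from (e), because $U_{a,i}$ begins with a letter from $T_{2i-1}$ while $U_{a',i}^{-1}$ begins with one from $T_{2i}$.

By (a), the remaining chosen marks of a relator all lie in one lane. This lane is not a piece, so it is not equal to any other lane. This proves (3).
\end{proof}

\subsection{Proof of Theorem I}
We may assume that $G$ is simple and simply connected and that $R$ is large. Let $L_1,\dots,L_e$ represent the distinct words among the lanes of Lemma \ref{lanes}. Put $H=G^e$ and $n=\dim H\leq dm\dim G$. Let $B$ be the power of $G$ indexed by the generators outside $S$.

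Divide $1,\dots,N$ into $t=\lfloor N/n\rfloor$ consecutive intervals $I_1,\dots,I_t$, each of size at least $n$. Let $X_\nu$ be the power of $G$ indexed by $\bigcup_{i\in I_\nu}S_i$, and define
\[
f_\nu\colon B\times X_\nu\to H,\qquad f_\nu=\Bigl(\,\prod_{i\in I_\nu}U_{a,i}\,c_{a,i}\Bigr)_{a=1}^e .
\]
Then $G^r=B\times\prod X_\nu$, and the product $f_1\cdots f_t$ evaluates the lanes.

By Lemma \ref{lanes}(1), the relators are words in the lanes and the generators outside $S$. Hence $W=\pi(b,f_1\cdots f_t)$ for a morphism $\pi\colon B\times H\to G^m$. By Lemma \ref{lanes}(3), each relator contains a coordinate of $H$, or its inverse, which occurs there once and in no other relator. We can solve for these $m$ coordinates. So $\pi$ and the remaining coordinates give an isomorphism $B\times H\cong B\times G^m\times G^{e-m}$ over $B$.

Let $Z_\nu\subset B$ be the closed set where $f_\nu(b,\cdot)$ is not dominant. By Lemma \ref{lanes}(2) and Proposition \ref{indep}, the image of $(U_{a,i})_a$ is generating for general $b$. This property is unaffected by right multiplication by $(c_{a,i})_a$. By Lemma \ref{growth}, $Z_\nu$ is therefore a proper subset of $B$.

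The set $Z_\nu$ is defined by conditions on the generators which occur in the words defining $f_\nu$. For different $\nu$, these words occupy disjoint parts of the relators. So each generator is involved in at most $d$ of the $Z_\nu$.

Let $B'$ be the set of points lying in fewer than $\lfloor t/4\rfloor$ of the $Z_\nu$, and put $s=\lfloor t/4d\rfloor$. By Lemma \ref{shearer}, the complement of $B'$ has codimension at least $s$. Take halves of sizes $\lfloor t/2\rfloor$ and $\lceil t/2\rceil$. Over $B'$, each half contains at least $s$ dominant maps.

Theorem \ref{families} now applies to every fibre of $W$. The number $s-2n-1$ is at least $c'R^\varepsilon-C'$, for constants $c'>0$ and $C'$ depending only on $G$, $d$ and $m$. Decreasing $\varepsilon$ and increasing $C$ gives the stated range. The statement about components follows from Section \ref{red} and the identification $\pi_0\Map_*(B\Gamma,BG)=H^2(\Gamma;\pi_1G)$. \qed

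\section{The compact case}\label{cpt}

Proposition \ref{constant} and Lemma \ref{hofib} apply to compact groups. What is missing is a supply of good maps, since a word map on a compact group may have very small image. Throughout this section, $K$ is compact, simple and simply connected.

\begin{proposition}\label{connected}
For every $\ell$ there is $t_0$ with the following property. Any convolution of at least $t_0$ word maps on $K$, given by nontrivial words of length at most $\ell$, is surjective and has connected fibres.
\end{proposition}

\subsection{Products of conjugacy classes}
Fix a bi-invariant metric on $K$. The \emph{size} $|g|$ of an element is its distance from the centre. Let $\mu(g)$ be the point of the fundamental alcove corresponding to the conjugacy class $C(g)$. If $g$ is close to the central element $z$, then $|g|=\|\mu(z^{-1}g)\|$. We use two known results.

First, the nonempty fibres of the multiplication map $C(g_1)\times\cdots\times C(g_t)\to K$ are connected \cite[Theorem 7.2]{AMM}.

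Second, Teleman and Woodward \cite[Theorem 1.1]{TW} determined when the classes of alcove points $a_i$ have $1$ in their product. This happens exactly when the $a_i$ satisfy a finite list of inequalities
\begin{equation}\label{horn}
\sum_i\langle\sigma_i\omega,a_i\rangle\leq q .
\end{equation}
Here $\omega$ is a fundamental weight, with associated flag variety $G/P$. The $\sigma_i$ index Schubert varieties in $G/P$ whose Gromov--Witten invariant of degree $q\geq0$ equals one. In particular, their codimensions add up to $\dim G/P+q\,c_1(G/P)$.

The Schubert variety of codimension zero corresponds to the lowest weight in the orbit of $\omega$, which is the negative of a fundamental weight. Call an index $i$ \emph{exceptional} if its Schubert variety has positive codimension. There is a constant $C_0$, depending only on $K$, such that every inequality \eqref{horn} has at most $C_0(q+1)$ exceptional indices, and such that
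\[
|\langle\sigma\omega,v\rangle|\leq C_0\|v\|\ \text{ for all }v,\qquad|\langle\sigma\omega,a\rangle|\leq C_0\ \text{ on the alcove.}
\]

\begin{lemma}\label{big}
For every $\delta>0$ there is $M$ such that any product of $M$ conjugacy classes of size at least $\delta$ equals $K$.
\end{lemma}
\begin{proof}
A noncentral class in the complexification $G$ is generating. Put $n=\dim K$. By Lemma \ref{growth} and the Zariski density of $K$, the map $(k_i)\mapsto\prod_{i=1}^nk_ig_ik_i^{-1}$ from $K^n$ to $K$ has a regular point whenever the $g_i$ are noncentral. By compactness, its image contains a ball of some fixed radius whenever all $|g_i|\geq\delta$. Radii add when balls are multiplied.
\end{proof}

\subsection{Increasing the size}
There are finitely many word maps $f\colon X\to K$ to consider, up to renaming the letters. Each is analytic, and each takes noncentral values by Borel's theorem.

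\begin{lemma}\label{arc}
There are $\delta,c>0$ with the following property, for each of these maps. Suppose that $f(x)$ is within distance $\delta$ of the central element $z$. Then there is an arc $x(\tau)$ starting at $x$, along which $|f|$ increases, such that
\[
\mu(z^{-1}f(x(\tau)))=\mu(z^{-1}f(x))+\tau v+o(\tau).
\]
Here $v$ is a unit vector with $\langle\omega,v\rangle\geq c$ for every fundamental weight $\omega$.
\end{lemma}
\begin{proof}
Since $K$ is simple, there is $c>0$ such that $\langle\omega,v\rangle\geq2c$ for all fundamental weights $\omega$ and all unit vectors $v$ in the positive chamber. Put $a(x)=\mu(z^{-1}f(x))$. This is a subanalytic map on the compact manifold $X$.

If $a(x)=0$, the curve selection lemma gives an arc from $x$ along which $a$ is otherwise nonzero. Parametrize it by $\|a\|$.

For the other points, choose finite Whitney stratifications of $X$ and the alcove such that $\{0\}$ is a stratum and $a$ maps strata submersively to strata \cite[Part I, Section 1.7]{GM}. Suppose that $0<\|a(x)\|<\delta$, with $\delta$ small. By Whitney's condition (b), the stratum through $a(x)$ has a unit tangent vector $v$ as close as we like to $a(x)/\|a(x)\|$. Lift $v$ to an arc in the stratum through $x$.
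\end{proof}

\begin{proof}[Proof of Proposition \ref{connected}]
Choose $\delta$ as in Lemma \ref{arc}, so small that $C_0^2\delta\leq1/2$ and that each of our word maps takes a value of size at least $\delta$. Choose $M$ as in Lemma \ref{big}. Let $f=f_1*\cdots*f_t$ with $t$ large, fix $g\in K$, and consider the compact semialgebraic set
\[
\Omega=\Bigl\{x\in\prod X_i: g\in C(f_1(x_1))\cdots C(f_t(x_t))\Bigr\}.
\]
The space of pairs $(k,x)\in K^t\times\prod X_i$ with $\prod k_if_i(x_i)k_i^{-1}=g$ maps properly onto $\Omega$. The fibres of this map are connected, by \cite{AMM} and the connectedness of centralizers in $K$. The same space maps onto $f^{-1}(g)$, by conjugating $x_i$ by $k_i$. So it suffices to show that $\Omega$ is nonempty and connected.

Call the coordinate $x_i$ \emph{large} if $|f_i(x_i)|\geq\delta$, and \emph{small} otherwise. A point with at least $M+1$ large coordinates lies in $\Omega$, and it stays in $\Omega$ when any one coordinate is moved arbitrarily. Moving the coordinates one at a time to fixed large values, we see that all such points lie in one component of $\Omega$. We show that every component contains such a point.

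On a given component, choose a point $x$ maximizing $\sum_i\min(|f_i(x_i)|,\delta)$. Suppose that $x$ has at most $M$ large coordinates. For each small coordinate, let $z_i$ be the central element nearest to $f_i(x_i)$, and put $a_i=\mu(z_i^{-1}f_i(x_i))$. Absorb the $z_i$ into $g$. Membership in $\Omega$ is then expressed by the inequalities \eqref{horn}, in these $a_i$ and at most $M+1$ further alcove points.

Consider one of these inequalities which is an equality at $x$. Its nonexceptional terms are nonpositive, so
\[
q\leq C_0(M+1)+C_0^2\delta(q+1).
\]
Thus $q$ is bounded independently of $t$. Hence the number of exceptional indices is at most some constant $E$ independent of $t$.

Move all the small coordinates simultaneously along the arcs of Lemma \ref{arc}. The left side of our inequality has initial derivative at most
\[
C_0E-c(t-M-E),
\]
which is negative when $t$ is large. The strict inequalities persist for a short time. So the path stays in $\Omega$ for a short time, while the sizes of the small coordinates increase. This contradicts the choice of $x$.
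\end{proof}

\subsection{Proof of Theorem II(2)}
By the K\"unneth theorem we may assume that $K$ is simple. A convolution of at least $t_0+1$ of our word maps has connected fibres, by Proposition \ref{connected}. Each fibre contains a regular point: choose a regular point for the first factor, and use the surjectivity of the convolution of the others. The critical locus is then nowhere dense, by analyticity. So this convolution is good.

The relator map of $K$ is thus a convolution of $s=\lfloor t/(t_0+1)\rfloor$ good maps, and it is proper. By Proposition \ref{constant} and Lemma \ref{hofib}, the inclusion of $\Hom(\Gamma,K)$ into the homotopy fibre is homologically $(s-\dim K-1)$--connected. The homotopy fibres for $K$ and $G$ are equivalent, since $K\hookrightarrow G$ is a homotopy equivalence. Part (1) of the theorem completes the proof. \qed

\appendix
\section{An isolated unitary representation}\label{app}

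We give here the example announced in the introduction.

\begin{proposition}
There is $d$ such that, for every $R$, some $C(R)$ one-relator presentation of valence at most $d$ defines a group $\Gamma$ with $\Hom(\Gamma,\SU_2)$ disconnected.
\end{proposition}

For large $R$, Theorem I shows that $\Hom(\Gamma,\SL_2\C)$ is irreducible and simply connected. So the inclusion of the unitary representations is not even injective on $\pi_0$.

\begin{proof}
View $\SU_2$ as the unit quaternions. The elements $a=e^{\mathbf i\pi/4}$ and $b=e^{\mathbf j\pi/4}$ generate the finite binary octahedral group $Q$. Fix defining relators $r_1,\dots,r_l$ for $Q$ on these generators. Put
\[
V(u,\alpha,\beta)=[u,\alpha u\alpha^{-1}]\,[u',\alpha u'\alpha^{-1}],\qquad u'=\beta u\beta^{-1}.
\]
Conjugation by $a$ is a quarter turn about the $\mathbf i$--axis. For $u=\exp\xi$, the $\mathbf i$--coordinate of $[u,aua^{-1}]$ is therefore $2|\xi_\perp|^2+O(|\xi|^3)$, where $\xi_\perp$ is the part of $\xi$ orthogonal to $\mathbf i$. Conjugation by $b$ makes the $\mathbf i$--axis orthogonal to itself. So for $(u,\alpha,\beta)$ near $(1,a,b)$, we have $|V-1|=O(|\xi|^2)$, and the $\mathbf i$--coordinate of $V$ is at least $|\xi|^2$.

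For large $N$, take generators $a_1,b_1,\dots,a_N,b_N$. Let $\Gamma$ be defined by the cyclic reduction $w$ of the word
\[
\prod_{\nu=1}^{l}V\bigl(r_\nu(a_1,b_1),a_1,b_1\bigr)\ \prod_{j=1}^{N-1}V(a_ja_{j+1}^{-1},a_j,b_j)\,V(b_jb_{j+1}^{-1},a_j,b_j).
\]
The valence is bounded independently of $N$. Let $\rho_0$ send every $a_j$ to $a$ and every $b_j$ to $b$.

Near $\rho_0$, write the first arguments of the factors $V$ as exponentials, and let $\sigma$ be the sum of the squared norms of the exponents. The $\mathbf i$--coordinate of the displayed word is at least $\sigma-O(\sigma^2)$. So near $\rho_0$ the relation holds only if $\sigma=0$, that is, only if the representation factors through $Q$. Representations of finite groups are locally rigid. Hence the conjugacy class of $\rho_0$ is open and closed in $\Hom(\Gamma,\SU_2)$, and it does not contain the trivial representation.

It remains to bound the pieces. Every generator occurs in $w$, since otherwise it could be deformed freely at $\rho_0$. So $|w|\geq2N$. All the occurrences of any one generator lie in a subword of length at most some $\ell_0$ independent of $N$.

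Suppose that there is a piece of length $2\ell_0+1$, and let $x$ be its middle letter. The piece contains every occurrence of $x^{\pm1}$, and so does its second reading. Both readings thus contain the shortest subword $U$ of $w$ which includes all these occurrences. If the readings have the same direction, they coincide. If they have opposite directions, then $U=U^{-1}$, which is impossible for a nontrivial reduced word. So every piece has length at most $2\ell_0$, and $w$ satisfies $C(R)$ for all $R\leq N/\ell_0$.
\end{proof}

\end{document}
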